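\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[Linear Growth of Local Operator Entanglement]{Linear Growth of Local Operator Entanglement in Random Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

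\begin{abstract}
We prove that the entanglement of a time-evolved local operator grows linearly in one-dimensional random brickwork circuits, for every local dimension and every gate distribution that is not supported on a coset of a proper closed subgroup. For Haar gates and for doped Clifford gates we also show that all R\'enyi entropies grow linearly in the whole interior of the butterfly cone, and that the mean entropy is comparable to the distance from the cut to the edge of this cone.
\end{abstract}

\maketitle

\section{Introduction}

Random circuits are the standard model of generic local quantum dynamics. Place a copy of $\bbC^q$, with $q\ge2$, at each site of $\bbZ$, and let $\mu$ be a probability measure on $U(q^2)$. A time step $W_t$ consists of a layer of gates on the bonds $\{2j,2j+1\}$, followed by a layer of gates on the bonds $\{2j-1,2j\}$. All gates are independent with law $\mu$. An operator $O$ acting on finitely many sites evolves by
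\begin{equation}\label{1.1}
O(0)=O,\qquad O(t)=W_tO(t-1)W_t^*.
\end{equation}

Let $\hh$ be the space of $q\times q$ matrices with inner product $q^{-1}\Tr(X^*Y)$, and let $\hh_A:=\bigotimes_{y\in A}\hh$, with norm $\|\cdot\|$. A local operator $X$ is a vector in $\hh_\Lambda$ for any large interval $\Lambda$, so it has reduced density matrices $\rho_A(X):=\Tr_{\Lambda\setminus A}|X\rangle\langle X|$. When $\|O\|=1$, let $\lambda_1(x,t)\ge\lambda_2(x,t)\ge\dots$ be the eigenvalues of $\rho_{(-\infty,x]}(O(t))$. The {\it local operator entanglement} and the {\it operator purity} at the cut $x$ are
\[
S(x,t):=-\sum_i\lambda_i(x,t)\ln\lambda_i(x,t)\qquad\text{and}\qquad \calP(x,t):=\sum_i\lambda_i(x,t)^2 .
\]

The study of these quantities goes back to Zanardi \cite{Zan}, Prosen and \v Znidari\v c \cite{PZ}, and Prosen and Pi\v zorn \cite{PP}. They govern the cost of representing $O(t)$ as a matrix product operator (see \cite{Dow} for rigorous statements). It has been conjectured since \cite{PZ,PP} that $S$ grows linearly in $t$ for generic dynamics and much more slowly for integrable dynamics. Jonay, Huse, and Nahum \cite{JHN} refined the first half of this conjecture, predicting that the graph of $S(\cdot,t)$ is an expanding pyramid whose base is the region to which $O$ has spread.

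Slow growth is known in a number of solvable models, see \cite{ADM,Dub,Poz,TD}, and it can also occur without integrability \cite{TP}. Much less is known about linear growth. The closest result is due to Bertini, Kos, and Prosen \cite{BKP}. For a class of ``completely chaotic'' dual-unitary circuits they found linear growth in limits that probe the edges of the light cone, and they conjectured a formula elsewhere. Other works treat large $q$ or late times \cite{CGC,KNRT}, or relate $S$ to out-of-time-order correlators \cite{DKM}. We know of no earlier proof of linear growth for \eqref{1.1} at fixed $q$, even when $\mu$ is the Haar measure.

The difficulty is that $\calP$ is quartic in $O(t)$. The spreading of $O(t)$ is a second moment question, which was solved exactly for Haar gates in \cite{NVH,KRPS}. Second moments cannot suffice here, because random Clifford gates have the same second moments and keep a Pauli operator a tensor product forever. The fourth moment operator has a spectral gap \cite{BHH}, but a direct use of the gap loses a dimensional factor $q^{Ct}$, which overwhelms the gain. The results on designs of logarithmic depth \cite{SHH,UD} do not address $S$ either, since at such depths the light cone keeps $O(t)$ far from a Haar conjugate of $O$.

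The goal of this paper is to prove the conjectured linear growth for \eqref{1.1}. We only need the following form of universality.

\smallskip
\begin{itemize}
\item[\textbf{(H1)}] The elements $U^{-1}U'$, with $U,U'$ in the support of $\mu$, generate a dense subgroup of $PU(q^2)$.
\end{itemize}
\smallskip

This holds for the Haar measure, and whenever the support of $\mu$ is a universal gate set that contains the identity. The gates may all be arbitrarily close to the identity. We obtain sharper results under a stronger hypothesis.

\smallskip
\begin{itemize}
\item[\textbf{(H2)}] $\mu$ satisfies \textbf{(H1)} and is a unitary $2$-design, that is, $U^{\otimes2}\otimes\bar U^{\otimes2}$ has the same mean under $\mu$ as under the Haar measure.
\end{itemize}
\smallskip

Besides the Haar measure, this includes a uniformly random two-qubit Clifford gate followed, with any probability $p\in(0,1)$, by a $T$ gate on its first qubit. Our main results are as follows.

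\begin{theorem}\label{T1}
Assume \textbf{(H1)}. There are $v,c>0$, depending only on $q$ and $\mu$, such that the following hold for each traceless local operator $O$ with $\|O\|=1$.

(i) We have
\[
\lim_{t\to\infty}\bbE\Big[\max_{|x|\le vt}\ \sum_{i\le e^{ct}}\lambda_i(x,t)\Big]=0,
\]
and consequently
\[
\lim_{t\to\infty}\bbP\Big[S(x,t)\ge \frac{ct}2\ \text{ for all }|x|\le vt\Big]=1 .
\]

(ii) Uniformly in sets of sites $J\subseteq[-vt,vt]$ with $|J|\le ct$, we have
\[
\lim_{t\to\infty}\bbE\,\big\|\rho_J(O(t))-q^{-2|J|}\Id\big\|_1=0 .
\]
\end{theorem}

In the next theorem, $v_B:=2\frac{q^2-1}{q^2+1}$ is the butterfly velocity from \cite{NVH,KRPS} (our steps have two layers).

\begin{theorem}\label{T2}
Assume \textbf{(H2)} and let $O$ be as above. There are $c,C>0$ such that for all $t\ge1$ and $x\in\bbZ$, with $d:=(v_Bt-|x|)_+$, we have
\[
\bbE\,\calP(x,t)\le Ce^{-cd^2/t},\qquad \bbP[S(x,t)<cd]\le Ce^{-cd^2/t},
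\]
as well as $\bbE\,S(x,t)\le 2d\ln q+C\sqrt t$.
\end{theorem}

\noindent{\it Remarks.} 1. The light cone gives $S(x,t)\le Ct$, so the order of growth in Theorem \ref{T1} is sharp. Part (i) also says that, with probability tending to one, all normalized matrix product operators of bond dimension at most $e^{ct}$ are almost orthogonal to $O(t)$. Clifford circuits show that \textbf{(H1)} cannot be dropped from either theorem.
\smallskip

2. Theorem \ref{T2} shows that $\bbE S(x,t)$ is comparable to $v_Bt-|x|$ once the latter exceeds a large multiple of $\sqrt t$, and that it is $O(\sqrt t)$ otherwise. This is the pyramid from \cite{JHN}, up to constant factors. Also, for each $v<v_B$ the Borel--Cantelli lemma yields $c'>0$ such that almost surely $\lambda_1(x,t)\le e^{-c't}$ for all large $t$ and all $|x|\le vt$. So all R\'enyi entropies grow linearly inside the cone.
\smallskip

3. We do not identify the exact growth rate, and we prove nothing about deterministic circuits or Hamiltonians.
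\smallskip

4. In the usual Heisenberg picture the gates are inverted and applied in reverse order. At each fixed time this gives a circuit of the same type, up to a shift by one site, and both hypotheses are preserved.

\subsection{Organization of the Paper}
Section \ref{S2} contains the notation and the spectral gap and entropy estimates that we need. In Section \ref{S3} we show that if the {\it averaged} state of an operator is dominated by a multiple of the maximally mixed state on an interval, then the operator soon becomes highly entangled there. The dimensional factor is removed by an argument modeled on that of Nash \cite{Nash}. In Section \ref{S4} we show that the region where the averaged state is maximally mixed expands at a positive speed, and deduce Theorem \ref{T1}. That argument draws on the entropy methods for hydrodynamic limits \cite{GPV,Yau}. Theorem \ref{T2} is proved in Section \ref{S5}.

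\section{Preliminaries and Notation}\label{S2}

Intervals are sets of consecutive integers, and an interval is {\it even} if it is a union of bonds $\{2j,2j+1\}$. Let $O$ act on $[-R,R]$ and let $t$ be large. We fix an even interval $\Lambda\supseteq[-3t,3t]$ with $|\Lambda|\le7t$. Gates that are not inside $\Lambda$ do not affect $O(s)$ for $s\le t$, and we discard them. Constants $c,C$ may change from line to line, and until Section \ref{S5} they depend only on $q$ and $\mu$.

We fix an orthonormal basis of $\hh$ containing the identity, and call tensor products of its elements {\it strings}. A string is {\it trivial} at $y$ if its factor at $y$ is the identity. The orthogonal projection onto the span of the strings that are trivial on $A$ is
\[
V_AX=q^{-|A|}(\Tr_AX)\otimes\Id .
\]
For operators acting {\it on} the spaces $\hh_A$, we denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the usual trace and Hilbert--Schmidt norms. We also write $\Ad_UX:=UXU^*$ and $\calP_A(X):=\Tr\rho_A(X)^2$, and we let $\calP_x:=\calP_{(-\infty,x]}$.

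If $O(t)=Y+Z$ and $r\ge1$, then
\begin{equation}\label{2.1}
\Big(\sum_{i\le r}\lambda_i(x,t)\Big)^{1/2}\le (r\calP_x(Y))^{1/4}+\|Z\|,\qquad \calP(x,t)\le8\calP_x(Y)+8\|Z\|^4 .
\end{equation}
Indeed, the $\ell^2$ norm of the $\lfloor r\rfloor$ largest singular values and the $\ell^4$ norm of all singular values are both matrix norms. Since $\lambda_i\le 1/i$, we also have
\begin{equation}\label{2.2}
S(x,t)\ge\Big(1-\sum_{i\le r}\lambda_i(x,t)\Big)\ln r .
\end{equation}

The {\it restriction} of a circuit to an interval $B$ keeps only the gates inside $B$. Induction on the number of layers gives the {\it light cone property}. If $W$ consists of $n$ steps, $W_B$ is its restriction to $B$, and $|B|>4n$, then $W=U_-U_+W_B$, where the unitary $U_-$ (resp.~$U_+$) acts only on the sites to the left (resp.~right) of $B$ and on the $2n$ leftmost (resp.~rightmost) sites of $B$.

\subsection{Moment Operators}

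Let $\kk:=\hh^{\otimes4}$ and $\kk_A:=\bigotimes_{y\in A}\kk$. For an even interval $B$, let $\Phi_B:=\bbE\Ad_{W}^{\otimes4}$, where $W$ is one step restricted to $B$. Let $P_B$ be the orthogonal projection onto the vectors in $\kk_B$ fixed by $\Ad_U^{\otimes 4}$ for all unitaries $U$ on $B$. Then $\Phi_BP_B=P_B\Phi_B=P_B$.

The following gap is due to Brand\~ao, Harrow, and Horodecki for Haar gates. We include the short extension to \textbf{(H1)}; see \cite{BHH,YSMY} for results of this kind.

\begin{lemma}\label{L2.1}
There is $\theta\in(0,1)$ such that $\|\Phi_B-P_B\|\le\theta$ for all even intervals $B$.
\end{lemma}

\begin{proof}
Let $M'$ and $M''$ be the averages of $\Ad^{\otimes4}$ over the two layers in $B$, so that $\Phi_B=M''M'$. Let $P'$ and $P''$ be the same averages for Haar gates, which are orthogonal projections. By \cite[Theorem 5(2)]{BHH}, there is $\gamma=\gamma(q)>0$ such that $\|\frac12(P'+P'')-P_B\|\le1-\gamma$ for all $B$. That is,
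\begin{equation}\label{2.3}
\|\psi-P'\psi\|^2+\|\psi-P''\psi\|^2\ge2\gamma\|\psi\|^2\qquad\text{when }P_B\psi=0 .
\end{equation}

Consider a single bond. If averaging $\Ad_U^{\otimes4}\psi$ over $\mu$ preserves the norm of $\psi$, then $\Ad_U^{\otimes4}\psi$ is the same for all $U$ in the support of $\mu$. By \textbf{(H1)}, $\psi$ is then fixed by all unitaries on the bond. Hence this average has norm $\theta_0<1$ on the orthogonal complement of the fixed vectors. It follows that $M'$ is the identity on the range of $P'$, preserves the kernel of $P'$, and has norm at most $\theta_0$ there. The same holds for $M''$ and $P''$.

Now let $P_B\psi=0$, $\psi_1:=M'\psi$, and $\psi_2:=M''\psi_1$. Then
\begin{align*}
\|\psi\|^2-\|\psi_1\|^2&\ge(1-\theta_0^2)\|\psi-P'\psi\|^2\ge(1-\theta_0^2)\|\psi_1-P'\psi_1\|^2,\\
\|\psi_1\|^2-\|\psi_2\|^2&\ge(1-\theta_0^2)\|\psi_1-P''\psi_1\|^2 .
\end{align*}
Adding these and applying \eqref{2.3} to $\psi_1$ gives $\|\psi\|^2\ge(1+2\gamma(1-\theta_0^2))\|\psi_2\|^2$.
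\end{proof}

For $\pi\in S_4$, let $e_\pi\in\kk$ be the operator that permutes the factors of $(\bbC^q)^{\otimes4}$ according to $\pi$. These are unit vectors, and $0<\langle e_\pi,e_{\pi'}\rangle\le q^{-1}$ when $\pi\ne\pi'$. By Schur--Weyl duality, the range of $P_B$ is spanned by the vectors $e_\pi^B:=\bigotimes_{y\in B}e_\pi$. If $|B|\ge6$, their Gram matrix is at least $1-23q^{-6}\ge\frac12$, and so
\begin{equation}\label{2.4}
P_B\le2\sum_{\pi\in S_4}|e_\pi^B\rangle\langle e_\pi^B| .
\end{equation}

We also need second moments. For an operator $\Gamma$ on $\hh_A$ with $A\supseteq B$, let $\Psi_B\Gamma:=\bbE[\Ad_W\Gamma\Ad_W^*]$, with $W$ as above. For any nonempty $B\subseteq A$, let $\calE_B\Gamma$ be the same average with $W$ a Haar unitary on all of $B$. Schur's lemma gives
\begin{equation}\label{2.5}
\calE_B\Gamma=V_B\otimes\Tr_B(V_B\Gamma)+\frac{\Id-V_B}{q^{2|B|}-1}\otimes\Tr_B((\Id-V_B)\Gamma).
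\end{equation}
The representation $\Ad\otimes\overline{\Ad}\cong\Ad^{\otimes2}$ is contained in $\Ad^{\otimes4}$, so Lemma \ref{L2.1} yields
\begin{equation}\label{2.6}
\|(\Psi_B-\calE_B)\Gamma\|_2\le\theta\|\Gamma-\calE_B\Gamma\|_2
\end{equation}
for even intervals $B$. The averaged state of the operator is
\[
\beta_s:=\bbE|O(s)\rangle\langle O(s)|=\Psi_\Lambda^s\beta_0 .
\]

\subsection{Entropy Estimates}

Let $\kappa:=2\ln q$. For a density matrix $\beta$ on $\hh_\Lambda$, denote by $H(\beta)\in[0,\kappa|\Lambda|]$ its von Neumann entropy and by $\beta_A$ its reduction to $\hh_A$. We define
\[
D_\beta(A):=\kappa|A|-H(\beta_A),\qquad p_\beta(A):=\Tr(V_A\beta),\qquad\delta_\beta(A):=\|\beta-\calE_A\beta\|_1 .
\]
The deficit $D_\beta(A)$ is nonnegative and convex in $\beta$. It is superadditive on disjoint sets, hence increasing in $A$, and it does not increase when we average over gates inside $A$. We will use Winter's continuity bound \cite[Lemma 2]{Win} in the following form. For disjoint $A,B$, with $A$ possibly empty,
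\begin{equation}\label{2.7}
\big|[H(\beta_{A\cup B})-H(\beta_A)]-[H(\beta'_{A\cup B})-H(\beta'_A)]\big|\le\kappa|B|\,\|\beta-\beta'\|_1+2 .
\end{equation}

\begin{lemma}\label{L2.2}
If $A,B$ are disjoint and $B\neq\emptyset$, then
\[
\kappa|B|\,p_\beta(B)-1\le D_\beta(A\cup B)-D_\beta(A)\le\kappa|B|\,(p_\beta(B)+\delta_\beta(B))+3 .
\]
\end{lemma}

\begin{proof}
Let $p:=p_\beta(B)$. Since $V_B$ has rank one on $\hh_B$, we have $H(\beta_B)\le H((\calE_B\beta)_B)\le\ln2+(1-p)\kappa|B|$. This and superadditivity give the first inequality.

Next let $\beta':=\calE_B\beta$. By \eqref{2.5}, $\beta'_{A\cup B}$ is a mixture of two product states with orthogonal supports and weights $p$ and $1-p$, and $\beta'_A=\beta_A$ is the same mixture of their factors on $A$. Therefore
\[
H(\beta'_{A\cup B})-H(\beta'_A)\ge(1-p)\ln(q^{2|B|}-1)\ge(1-p)\kappa|B|-1,
\]
and \eqref{2.7} gives the second inequality.
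\end{proof}

The next lemma shows that a state that produces little entropy is close to local equilibrium.

\begin{lemma}\label{L2.3}
(i) If $B\subseteq A$ is an even interval, $\beta$ is a density matrix on $\hh_A$, and $g:=\sqrt\beta$, then
\[
H(\Psi_B\beta)-H(\beta)\ge(1-\theta^2)\|g-\calE_Bg\|_2^2 .
\]

(ii) Let $B_i\subseteq\Lambda$ be disjoint even intervals, and let $B_i'\subseteq B_i$ contain neither endpoint of $B_i$. If $\beta$ is a density matrix on $\hh_\Lambda$ and $\beta':=\Psi_\Lambda\beta$, then
\[
\sum_i\delta_{\beta'}(B_i')^2\le C(H(\beta')-H(\beta)).
\]
\end{lemma}

\begin{proof}
(i) The left-hand side is the expected relative entropy of $\Ad_W\beta\Ad_W^*$ with respect to $\Psi_B\beta$. The relative entropy of $\rho$ with respect to $\rho'$ is at least $-2\ln\Tr(\sqrt\rho\sqrt{\rho'})\ge\|\sqrt\rho-\sqrt{\rho'}\|_2^2$ (see \cite{CL}). So the left-hand side is at least the variance of $\Ad_Wg\Ad_W^*$, which equals $1-\|\Psi_Bg\|_2^2$. The claim now follows from \eqref{2.6}.

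(ii) We can perform $\Psi_\Lambda$ by applying $\Psi_{B_1},\Psi_{B_2},\dots$ in turn, and then the remaining gates. None of these operations decreases the entropy. Let $g$ be the square root of the state just before $\Psi_{B_i}$ is applied, and let $h:=\calE_{B_i}g$. Then $h^2$ is fixed by $\Psi_{B_i}$ and by $\calE_{B_i'}$, and $\|g^2-h^2\|_1\le2\|g-h\|_2$. The operations that follow $\Psi_{B_i}$ act outside $B_i'$, so they commute with $\calE_{B_i'}$, and all these maps contract the trace norm. Hence $\delta_{\beta'}(B_i')\le4\|g-h\|_2$. It remains to apply (i) and sum over $i$.
\end{proof}

\section{A Scrambling Lemma}\label{S3}

In this section we pass from second moments to fourth moments. The constants below do not depend on $\Lambda$.

\begin{lemma}\label{L3.1}
Assume \textbf{(H1)}. There are $c_*,C>0$ such that the following holds. Let $I\subseteq\Lambda$ be an even interval with $16n$ sites, and let $I^\circ$ consist of its middle $8n$ sites. Let $X\in\hh_\Lambda$ be random, with $\|X\|\le1$ and
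\begin{equation}\label{3.1}
\bbE\rho_I(X)\le Kq^{-2|I|}\Id
\end{equation}
for some $K\ge1$. If $Y$ is obtained from $X$ by $n$ steps that are independent of $X$, then for all $x\in I^\circ$ and $J\subseteq I^\circ$ we have
\[
\bbE\calP_x(Y)\le CKe^{-c_*n}\qquad\text{and}\qquad\bbE\big\|\rho_J(Y)-q^{-2|J|}\|Y\|^2\Id\big\|_2^2\le CKe^{-c_*n}.
\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Let $A$ be either $(-\infty,x]$ or $J$. By the light cone property, restricting the $n$ steps to $I$ changes neither $\calP_x(Y)$ nor $\rho_J(Y)$. So let $X_u$ be the result of applying $u$ restricted steps to $X$, and take $Y=X_n$. Since $\Psi_I$ is positive and fixes $\Id$, each $X_u$ satisfies \eqref{3.1}. In particular, for all $G\subseteq I$ we have
\begin{equation}\label{3.2}
\bbE\|V_GX_u\|^4\le\bbE\|V_GX_u\|^2\le Kq^{-2|G|}.
\end{equation}

{\it Step 1: Replicas.} We use the usual description of purities by permutations (see, e.g., \cite{ZN}). For a {\it pattern} $\omega\in S_4^G$, let $e_\omega:=\bigotimes_{y\in G}e_{\omega_y}$. If $\psi\in\kk_{G'}$ and $G\subseteq G'$, then $\langle e_\omega,\psi\rangle\in\kk_{G'\setminus G}$ denotes the partial inner product. Let $\sigma:=(12)(34)$ and $\tau:=(14)(23)$, so that $\langle e_\sigma,e_\tau\rangle=q^{-2}$. Let $\omega^A$ be the pattern on $\Lambda$ that equals $\sigma$ on $A$ and $\tau$ elsewhere. With $X^{[4]}:=X\otimes X^*\otimes X\otimes X^*$, inserting the Schmidt decomposition of $X$ gives
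\[
\calP_A(X)=q^{2|\Lambda|}\langle e_{\omega^A},X^{[4]}\rangle .
\]
Define two vectors in $\kk_I$ by
\[
a:=e_{\omega^A|_I}\qquad\text{and}\qquad b_u:=q^{2|\Lambda|}\,\bbE\,\langle e_{\omega^A|_{\Lambda\setminus I}},X_u^{[4]}\rangle .
\]
Then $b_{u+1}=\Phi_Ib_u$ and $\bbE\calP_A(Y)=\langle a,b_n\rangle$.

{\it Step 2: A bound that holds at all times.} We claim that for all $u\ge0$, $F\subseteq I$, and $\omega\in S_4^{I\setminus F}$, we have
\begin{equation}\label{3.3}
\|\langle e_\omega,b_u\rangle\|\le Kq^{2|F|}.
\end{equation}
Extend $\omega$ by $\omega^A$ on $\Lambda\setminus I$. Let $T$ be the array of matrix entries of $q^{-|\Lambda|/2}X_u$, whose Euclidean norm is $\|X_u\|$. Then $q^{2|\Lambda|}\|\langle e_\omega,X_u^{[4]}\rangle\|$ equals $q^{2|F|}$ times the Euclidean norm of a contraction of the four arrays $T,T^*,T,T^*$. In this contraction the indices at sites of $F$ stay free, and the indices at any other site $y$ are paired according to $\omega_y$.

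The $i$th array is contracted with itself precisely at the sites of $G_i:=\{y\,|\,\omega_y(i)=i\}$. We have $G_i\subseteq I$ because $\sigma$ and $\tau$ have no fixed points. These self-contractions are partial traces, and they produce an array of Euclidean norm $q^{|G_i|/2}\|V_{G_i}X_u\|$. All remaining contractions join different arrays. By Cauchy--Schwarz, contracting two arrays over all their common indices gives an array whose norm is at most the product of their norms. Applying this three times, and then using H\"older's inequality and \eqref{3.2}, we obtain
\[
\|\langle e_\omega,b_u\rangle\|\le q^{2|F|}\,\bbE\prod_{i=1}^4q^{|G_i|/2}\|V_{G_i}X_u\|\le q^{2|F|}\prod_{i=1}^4\Big(q^{2|G_i|}\bbE\|V_{G_i}X_u\|^4\Big)^{1/4}\le Kq^{2|F|}.
\]

{\it Step 3: Decay of the norm.} Taking $F=I$ in \eqref{3.3} only gives $\|b_0\|\le Kq^{32n}$. We will now show that $\|b_u\|$ soon becomes subexponential in $n$.

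Let $m$ be the smallest even integer with $m\ge n^{1/3}$. Partition $I$ into $M\le16n/m$ even intervals, called blocks, with lengths in $[m,2m]$. For any family $\calF$ of blocks, let
\[
Q_\calF:=\bigotimes_{B\in\calF}(\Id-P_B)\otimes\bigotimes_{B\notin\calF}P_B .
\]
These $2^M$ projections are mutually orthogonal, sum to $\Id$, and commute with $\bigotimes_B\Phi_B$. Moreover, $\Phi_I$ is $\bigotimes_B\Phi_B$ followed by a contraction, namely the average over the second layer gates that join adjacent blocks. So Lemma \ref{L2.1} yields
\[
\|b_{u+1}\|^2\le\sum_\calF\theta^{2|\calF|}\|Q_\calF b_u\|^2\le\theta^{2m}\|b_u\|^2+\sum_{|\calF|<m}\|Q_\calF b_u\|^2 .
\]
If $|\calF|<m$, then the union $F$ of the blocks in $\calF$ has at most $2m^2$ sites. Applying \eqref{2.4} to each of the other blocks, and then using \eqref{3.3}, we find that
\[
\|Q_\calF b_u\|^2\le\Big\|\bigotimes_{B\notin\calF}P_B\,b_u\Big\|^2\le48^MK^2q^{8m^2}.
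\]
Hence $\|b_{u+1}\|^2\le\theta^{2m}\|b_u\|^2+K^2e^{Cn^{2/3}}$. For $u_0:=\lfloor n/2\rfloor$ and large $n$ we have $\theta^{2mu_0}q^{64n}\le1$, and therefore
\begin{equation}\label{3.4}
\|b_{u_0}\|\le Ke^{Cn^{2/3}}.
\end{equation}

{\it Step 4: Conclusion.} We apply Lemma \ref{L2.1} to the remaining $n-u_0$ steps. By \eqref{3.4}, any $a'\in\kk_I$ with $\|a'\|\le1$ satisfies
\begin{equation}\label{3.5}
|\langle a',b_n\rangle|\le\big(\|P_Ia'\|+\theta^{n/2}\big)Ke^{Cn^{2/3}}.
\end{equation}

If $A=(-\infty,x]$, then $\omega^A$ differs from each constant pattern on at least $4n$ sites of $I$. So $|\langle e_\pi^I,a\rangle|\le q^{-4n}$ for all $\pi\in S_4$, and \eqref{2.4} gives $\|P_Ia\|\le7q^{-4n}$. The first claim follows from \eqref{3.5} with $a'=a$.

If $A=J$, let $a':=a-q^{-2|J|}e_\tau^I$. This vector is orthogonal to $e_\tau^I$ and has norm at most one. Also $|\langle e_\pi^I,a'\rangle|\le2q^{-8n}$ for $\pi\ne\tau$, so $\|P_Ia'\|\le14q^{-8n}$. Since $\langle e_\tau^I,b_n\rangle=\bbE\calP_\emptyset(Y)=\bbE\|Y\|^4$, we have
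\[
\langle a',b_n\rangle=\bbE\big[\calP_J(Y)-q^{-2|J|}\|Y\|^4\big]=\bbE\big\|\rho_J(Y)-q^{-2|J|}\|Y\|^2\Id\big\|_2^2,
\]
and \eqref{3.5} yields the second claim.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

To use Lemma \ref{L3.1}, we need to know that $\beta_s$ is nearly maximally mixed on a macroscopic interval. Under \textbf{(H1)} alone the weights of the strings need not evolve by a Markov chain, so we will argue with entropy instead. Let
\[
v_0:=\frac{1-\theta^2}{4\kappa}<\frac15\qquad\text{and}\qquad I_t:=\Big[-\frac{v_0t}4,\frac{v_0t}4\Big]\cap\bbZ .
\]

\begin{proposition}\label{P4.1}
We have $\max_{3t/4\le s\le t}D_{\beta_s}(I_t)=o(t)$ as $t\to\infty$.
\end{proposition}

\subsection{Propagation of the Mixed Region}

For an interval $J$, let $J^{(r)}$ be $J$ enlarged by $r$ sites at each end (or shortened, when $r<0$). We first show that on a short time interval, the entropy produced inside $J$ pays for moving its endpoints outward at speed $v_0$.

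\begin{lemma}\label{L4.2}
Let $T\ge1$ be an integer and $w\in[0,v_0T]$ an even integer. Let $J$ be an even interval with $|J|\ge6T$ and $J^{(4T)}\subseteq\Lambda$, and let $B_\pm$ be the two components of $J^{(4T)}\setminus J^{(-2T)}$. If $\gamma$ is a density matrix on $\hh_\Lambda$ and $\gamma':=\Psi_\Lambda^T\gamma$, then
\[
D_{\gamma'}(J^{(w)})\le\Big(1+\frac T{|J|}\Big)D_\gamma(J)+6\kappa T\,(\delta_\gamma(B_-)+\delta_\gamma(B_+))+C .
\]
\end{lemma}

\begin{proof}
Write $L:=J^{(4T)}$, $p_\pm:=p_\gamma(B_\pm)$, and $\delta_\pm:=\delta_\gamma(B_\pm)$. Let $\gamma_u:=\Psi_L^u(\gamma_L)$, a density matrix on $\hh_L$, and let $\Delta:=H(\gamma_T)-H(\gamma_0)$. By the light cone property, $\gamma'$ and $\gamma_T$ have the same reduction to $J^{(w)}$.

Let $R_\pm\subseteq B_\pm$ be the components of $L\setminus J^{(w)}$, which have $4T-w\ge3T$ sites each. An operator that acts trivially on $B_\pm$ still acts trivially on $R_\pm$ after at most $T$ steps restricted to $L$. Thus
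\begin{equation}\label{4.1}
p_{\gamma_u}(R_\pm)\ge p_\pm\qquad\text{for }0\le u\le T.
\end{equation}
The components of $J\setminus J^{(-2T)}$ have $2T$ sites each and lie in $B_\pm$, while $|B_\pm|=6T$. Lemma \ref{L2.2} and \eqref{4.1} therefore give
\begin{align*}
D_\gamma(J^{(-2T)})&\le D_\gamma(J)-2T\kappa(p_-+p_+)+2,\\
D_\gamma(L)&\le D_\gamma(J^{(-2T)})+6T\kappa(p_-+p_++\delta_-+\delta_+)+6,\\
D_{\gamma'}(J^{(w)})&\le D_\gamma(L)-\Delta-(4T-w)\kappa(p_-+p_+)+2 .
\end{align*}
When we add these, the multiples of $T(p_-+p_+)$ cancel and we obtain
\begin{equation}\label{4.2}
D_{\gamma'}(J^{(w)})\le D_\gamma(J)+\kappa w(p_-+p_+)-\Delta+6\kappa T(\delta_-+\delta_+)+10 .
\end{equation}

It remains to estimate $p_\pm$. The number $p_0:=p_{\gamma_u}(L)$ does not depend on $u$. Let $g:=\sqrt{\gamma_u}$. By \eqref{2.5}, we have $\calE_Lg=\alpha V_L+\alpha'(\Id-V_L)$ with $|\alpha'|^2\le(q^{2|L|}-1)^{-1}$. The projection $V_{R_\pm}-V_L$ has rank $q^{2|L|-2|R_\pm|}-1$, so $\|(V_{R_\pm}-V_L)\calE_Lg\|_2^2\le q^{-6T}$. Hence \eqref{4.1} and Lemma \ref{L2.3}(i) yield
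\[
p_\pm\le p_0+\|(V_{R_\pm}-V_L)g\|_2^2\le p_0+\frac2{1-\theta^2}\big(H(\gamma_{u+1})-H(\gamma_u)\big)+2q^{-6T}.
\]
Summing over $0\le u<T$ and using $w\le v_0T$ and the definition of $v_0$, we get
\[
\kappa w(p_-+p_+)\le2\kappa v_0Tp_0+\Delta+C .
\]
Finally, Lemma \ref{L2.2} with $A=\emptyset$ gives $\kappa p_0\le\kappa p_\gamma(J)\le(D_\gamma(J)+1)/|J|$. Inserting the last two bounds into \eqref{4.2} finishes the proof.
\end{proof}

We now iterate this estimate. To control the errors $\delta_\gamma(B_\pm)$, we consider many parallel trajectories of the endpoints and keep the best one.

\begin{lemma}\label{L4.3}
For each $\eta>0$ there is $C_\eta$ such that the following holds for all large $t$. If $J_0\subseteq[-\frac{v_0t}8,\frac{v_0t}8]$ is an interval with $|J_0|\ge\eta t$, and a density matrix $\gamma$ on $\hh_\Lambda$ satisfies $D_\gamma(J_0)\le1$, then for all integers $u\in[\frac t2,t]$ we have
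\[
D_{\Psi_\Lambda^u\gamma}(I_t)\le C_\eta t^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $T:=\lfloor t^{1/4}\rfloor$ and $w:=2\lfloor v_0T/2\rfloor$. Write $u=u_0+kT$ with $1\le u_0\le T$, and let $\gamma_j:=\Psi_\Lambda^{u_0+jT}\gamma$. Remove $2T$ or $2T+1$ sites from each end of $J_0$ to obtain an even interval $J_*$, and let
\[
J_{z,j}:=J_*^{(jw-10Tz)}\qquad\text{for }0\le z<N:=\Big\lfloor\frac{\eta t}{50T}\Big\rfloor\text{ and }0\le j\le k .
\]
For large $t$, these are even intervals with $|J_{z,j}|\ge\eta t/2$ and $J_{z,j}^{(4T+2)}\subseteq\Lambda$. The light cone property shows that $D_{\gamma_0}(J_{z,0})\le D_\gamma(J_0)\le1$.

Let $\delta_{z,j}^\pm:=\delta_{\gamma_j}(B_\pm)$, with $B_\pm$ the intervals from Lemma \ref{L4.2} for $J=J_{z,j}$. For a fixed $j$, these $2N$ intervals are even and are separated by gaps of at least $4T$ sites. They stay disjoint when enlarged by two sites at each end. So Lemma \ref{L2.3}(ii) bounds $\sum_{z,\pm}(\delta_{z,j}^\pm)^2$ by $C$ times the entropy produced in step $u_0+jT$. The entropy produced in all steps together is at most $\kappa|\Lambda|\le Ct$. Hence there is $z$ such that
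\[
\sum_{j<k}\sum_\pm(\delta_{z,j}^\pm)^2\le \frac{Ct}N\le C_\eta T .
\]
Since $k\le t/T$, Cauchy--Schwarz gives $\sum_{j<k}\sum_\pm\delta_{z,j}^\pm\le C_\eta\sqrt t$. Applying Lemma \ref{L4.2} $k$ times with this $z$ now yields
\[
D_{\gamma_k}(J_{z,k})\le\Big(1+\frac{2T}{\eta t}\Big)^k\big(1+C_\eta T\sqrt t+Ck\big)\le C_\eta t^{3/4}.
\]
Finally, $J_{z,k}\supseteq I_t$ because $\emptyset\ne J_{z,0}\subseteq J_0$ and $kw\ge(\frac12-o(1))v_0t$.
\end{proof}

\subsection{Proof of Proposition \ref{P4.1}}

We will show that at an early time, the averaged state is close to a mixture of states to which Lemma \ref{L4.3} applies.

Let $s_0:=\lfloor v_0t/20\rfloor$. As $H(\beta_s)$ is nondecreasing in $s$ and at most $Ct$, there is $s_*\in[s_0/2,s_0]$ with $H(\beta_{s_*})-H(\beta_{s_*-1})\le C$. Let $\beta:=\beta_{s_*}$, and let $\nu(\xi):=\langle\xi,\beta\xi\rangle$, which is a probability measure on strings $\xi$. For large $t$ it is carried by strings that are trivial outside $[-\frac{v_0t}9,\frac{v_0t}9]$.

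Since $O$ is traceless, \eqref{2.5} and \eqref{2.6} give
\[
\|\beta\|_2\le\theta^{s_*}+(q^{2|\Lambda|}-1)^{-1/2}\le e^{-c_1t}
\]
for some $c_1>0$. If $c_2>0$ is small, then at most $e^{c_1t}$ strings have fewer than $c_2t$ nontrivial sites. By Cauchy--Schwarz, these strings have total $\nu$-measure at most $e^{-c_1t/2}$.

Fix $\eps>0$, and let $k,M$ be integers to be chosen. For large $t$, take an even interval that contains $[-\frac{v_0t}9,\frac{v_0t}9]\cap\bbZ$, lies in $[-\frac{v_0t}8,\frac{v_0t}8]$, and splits into $M$ even intervals $B_i$ of equal length. Let $B_i'$ be $B_i$ without its endpoints, so that $\frac{v_0t}{5M}\le|B_i'|\le\frac tM$. Lemma \ref{L2.3}(ii) gives $\sum_i\delta_\beta(B_i')^2\le C$, and hence $\frac1M\sum_i\delta_\beta(B_i')\le CM^{-1/2}$. Also, a string in the support of $\nu$ with at least $c_2t$ nontrivial sites is nontrivial somewhere in at least $c_2M/2$ of the sets $B_i'$.

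Pick $k$ indices from $\{1,\dots,M\}$ independently and uniformly, and let $\calG$ be the set of chosen indices. Then the expectation of
\begin{equation}\label{4.3}
p_\beta\Big(\bigcup_{i\in\calG}B_i'\Big)+\sum_{i\in\calG}\delta_\beta(B_i')
\end{equation}
is at most $e^{-c_1t/2}+(1-c_2/2)^k+CkM^{-1/2}$. We choose first $k$ and then $M$, depending on $\eps$ but not on $t$, so that this is at most $\eps$ for all large $t$. Then we fix a set $\calG$ for which \eqref{4.3} is at most $\eps$.

The state $\tilde\beta:=\big(\prod_{i\in\calG}\calE_{B_i'}\big)\beta$ satisfies $\|\tilde\beta-\beta\|_1\le\eps$. By \eqref{2.5}, it is a convex combination of density matrices, one of which has weight at most $\eps$. Each of the others reduces to $(\Id-V_{B_i'})/(q^{2|B_i'|}-1)$ on some $B_i'$, and so has deficit at most one there. If $\frac{3t}4\le s\le t$, then $s-s_*\in[\frac t2,t]$, and Lemma \ref{L4.3} applies to these states with $\eta:=\frac{v_0}{5M}$. Convexity of the deficit and \eqref{2.7} now yield
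\[
D_{\beta_s}(I_t)\le C_\eta t^{3/4}+2\eps\kappa|I_t|+2 .
\]
Since $\eps>0$ was arbitrary, the proposition follows. \qed

\subsection{Conclusion of the Proof}

Let $n:=\lfloor v_0t/32\rfloor$, $s:=t-n$, and $I:=\{-8n,\dots,8n-1\}\subseteq I_t$. With $c_*$ from Lemma \ref{L3.1}, set
\[
v:=\frac{v_0}9,\qquad c:=\frac{c_*v_0}{300\kappa},\qquad K:=e^{c_*n/2}.
\]
For large $t$ we then have $[-vt,vt]\cap\bbZ\subseteq I^\circ$ and $\kappa ct\le c_*n/8$.

Let $\Pi$ be the spectral projection of $(\beta_s)_I$ corresponding to the eigenvalues that are at most $Kq^{-2|I|}$. Then $X:=\Pi O(s)$ satisfies \eqref{3.1}. The deficit $D_{\beta_s}(I)$ is the sum of $\ell\ln(q^{2|I|}\ell)$ over all $q^{2|I|}$ eigenvalues $\ell$ of $(\beta_s)_I$, and each term is at least $-q^{-2|I|}$. Therefore Proposition \ref{P4.1} gives
\[
\bbE\|O(s)-X\|^2=\Tr\big((\Id-\Pi)(\beta_s)_I\big)\le\frac{D_{\beta_s}(I)+1}{\ln K}\to0 .
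\]

Let $Y$ be the result of applying the last $n$ steps to $X$, and let $Z:=O(t)-Y$. Then $\bbE\|Z\|^2\to0$, and Lemma \ref{L3.1} shows that
\[
\bbE\Big[\max_{x\in I^\circ}e^{ct}\calP_x(Y)\Big]\le Cn\,e^{c_*n/8}e^{-c_*n/2}\to0 .
\]
Claim (i) follows from \eqref{2.1} and \eqref{2.2} with $r=e^{ct}$.

For (ii), note that $\|\rho_J(O(t))-\rho_J(Y)\|_1\le2\|Z\|$ and $1-\|Y\|^2=\|Z\|^2$. On $\hh_J$ we have $\|\cdot\|_1\le q^{|J|}\|\cdot\|_2$, and $q^{|J|}\le e^{c_*n/8}$. So Lemma \ref{L3.1} yields
\[
\bbE\big\|\rho_J(O(t))-q^{-2|J|}\Id\big\|_1\le2\bbE\|Z\|+\bbE\|Z\|^2+Ce^{c_*n/8}e^{-c_*n/4}\to0 .
\]
This proves Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}

Constants may now also depend on $R$, so we can assume that $t$ is large.

\subsection{The Markov Chain on Strings}

Under \textbf{(H2)}, the average over one gate is given by \eqref{2.5}, with $B$ the corresponding bond. This leads to a well-known description of $\beta_s$ \cite{HL,NVH,KRPS}. For $s\ge1$, it is diagonal in the basis of strings, and its diagonal is the law of a Markov chain $\xi_s$ started from the distribution $|\langle\xi,O\rangle|^2$. In this chain a gate leaves a trivial pair unchanged, and it replaces any other pair by one chosen uniformly from the $q^4-1$ nontrivial pairs. The uniform measure on strings is invariant.

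Let $l_s$ and $r_s$ be the leftmost and rightmost nontrivial sites of $\xi_s$. Suppose that the gate containing the rightmost nontrivial site acts on $\{y,y+1\}$. Then the corresponding gate in the next layer acts on $\{y+1,y+2\}$ with probability $\frac{q^2}{q^2+1}$, and on $\{y-1,y\}$ otherwise. So $r_s$ differs by at most $R+3$ from a sum of $2s$ independent signs with mean $v_B/2$. The same holds for $-l_s$, and Hoeffding's inequality gives
\begin{equation}\label{5.1}
\bbP[|r_s-v_Bs|\ge h]+\bbP[|l_s+v_Bs|\ge h]\le Ce^{-ch^2/s}\qquad\text{for all }h\ge0 .
\end{equation}

Next let $\xi'_s$ be a second copy of the chain, which uses the same random pairs. We let $\xi'_0$ equal $\xi_0$ on $[-R,R]$ and be independent and uniform elsewhere. Then $\xi_s'=\xi_s$ on $[l_s,r_s]$ for all $s$, by induction over the layers. Indeed, a gate that meets the current interval $[l,r]$ either lies inside it, in which case its two inputs agree, or it contains $l$ or $r$, in which case both inputs are nontrivial. Either way the outputs agree, and the new interval is covered by these gates.

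The law of $\xi'_0$, and hence that of $\xi_s'$, is at most $K:=q^{2(2R+1)}$ times the uniform measure. So for any interval $I$ and any string $\zeta$ on $I$ we have
\begin{equation}\label{5.2}
\bbP\big[I\subseteq[l_s,r_s]\text{ and }\xi_s|_I=\zeta\big]\le Kq^{-2|I|}.
\end{equation}

\subsection{The Lower Bounds}

We may assume that $d\ge100$. Let $n:=\lfloor d/100\rfloor$ and $s:=t-n$, and let $I$ be an even interval with $16n$ sites and $x\in I^\circ$. Then $I\subseteq[x-12n,x+12n]$, and $v_B\le2$ gives
\[
v_Bs-|x|-12n\ge d-14n\ge d/2 .
\]
Let $X$ be the orthogonal projection of $O(s)$ onto the span of the strings whose leftmost and rightmost nontrivial sites $l,r$ satisfy $I\subseteq[l,r]$. Since $\beta_s$ is diagonal, \eqref{5.2} shows that $X$ satisfies \eqref{3.1}. Write $O(t)=Y+Z$, where $Y$ is the result of applying the last $n$ steps to $X$. Then Lemma \ref{L3.1} and \eqref{5.1} yield
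\[
\bbE\calP_x(Y)\le Ce^{-c_*n}\qquad\text{and}\qquad\bbE\|Z\|^2=\bbP[I\not\subseteq[l_s,r_s]]\le Ce^{-cd^2/t}.
\]
Since $n\ge\frac d{200}\ge\frac{d^2}{400t}$ and $\|Z\|\le1$, the bound on $\bbE\calP(x,t)$ follows from \eqref{2.1}.

Now let $r:=e^{c_*n/2}$. By Markov's inequality, we have $r\calP_x(Y)\le4^{-4}$ and $\|Z\|\le\frac14$ outside an event of probability at most $Ce^{-cd^2/t}$. When both inequalities hold, \eqref{2.1} and \eqref{2.2} give $S(x,t)\ge\frac38c_*n\ge cd$. This proves the second bound.

\subsection{The Upper Bound}

Let $x\ge0$. By concavity of the entropy, $\bbE S(x,t)$ is at most the entropy of the reduction of $\beta_t$ to $(x,\infty)$, which is the Shannon entropy of $\xi_t$ restricted to this set. Conditioning on $r_t$ and using \eqref{5.1}, we obtain
\[
\bbE S(x,t)\le\ln|\Lambda|+\kappa\,\bbE(r_t-x)_+\le\kappa d+C\sqrt t .
\]
For $x<0$ we argue in the same way with $(-\infty,x]$ and $l_t$. This completes the proof. \qed

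\begin{thebibliography}{99}

\bibitem{ADM} V.~Alba, J.~Dubail, and M.~Medenjak, {\it Operator entanglement in interacting integrable quantum systems: the case of the Rule 54 chain}, Phys. Rev. Lett. {\bf 122} (2019), 250603.

\bibitem{BKP} B.~Bertini, P.~Kos, and T.~Prosen, {\it Operator entanglement in local quantum circuits I: Chaotic dual-unitary circuits}, SciPost Phys. {\bf 8} (2020), 067.

\bibitem{BHH} F.~G.~S.~L. Brand\~ao, A.~W. Harrow, and M.~Horodecki, {\it Local random quantum circuits are approximate polynomial-designs}, Comm. Math. Phys. {\bf 346} (2016), 397--434.

\bibitem{CL} E.~A. Carlen and E.~H. Lieb, {\it Remainder terms for some quantum entropy inequalities}, J. Math. Phys. {\bf 55} (2014), 042201.

\bibitem{CGC} G.~I. Correr, J.~Goold, and M.~Cattaneo, {\it A derivation of the late-time volume law for local operator entanglement}, preprint, arXiv:2603.25387.

\bibitem{Dow} N.~Dowling, {\it Classical simulability from operator entanglement scaling}, preprint, arXiv:2603.05656.

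\bibitem{DKM} N.~Dowling, P.~Kos, and K.~Modi, {\it Scrambling is necessary but not sufficient for chaos}, Phys. Rev. Lett. {\bf 131} (2023), 180403.

\bibitem{Dub} J.~Dubail, {\it Entanglement scaling of operators: a conformal field theory approach, with a glimpse of simulability of long-time dynamics in 1+1d}, J. Phys. A {\bf 50} (2017), 234001.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan, {\it Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. {\bf 118} (1988), 31--59.

\bibitem{HL} A.~W. Harrow and R.~A. Low, {\it Random quantum circuits are approximate 2-designs}, Comm. Math. Phys. {\bf 291} (2009), 257--302.

\bibitem{JHN} C.~Jonay, D.~A. Huse, and A.~Nahum, {\it Coarse-grained dynamics of operator and state entanglement}, preprint, arXiv:1803.00089.

\bibitem{KRPS} C.~W. von Keyserlingk, T.~Rakovszky, F.~Pollmann, and S.~L. Sondhi, {\it Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws}, Phys. Rev. X {\bf 8} (2018), 021013.

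\bibitem{KNRT} J.~Kudler-Flam, M.~Nozaki, S.~Ryu, and M.~T. Tan, {\it Entanglement of local operators and the butterfly effect}, Phys. Rev. Research {\bf 3} (2021), 033182.

\bibitem{NVH} A.~Nahum, S.~Vijay, and J.~Haah, {\it Operator spreading in random unitary circuits}, Phys. Rev. X {\bf 8} (2018), 021014.

\bibitem{Nash} J.~Nash, {\it Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. {\bf 80} (1958), 931--954.

\bibitem{Poz} B.~Pozsgay, {\it Square-root growth of operator entanglement in an integrable brickwork circuit}, preprint, arXiv:2609.39401.

\bibitem{PP} T.~Prosen and I.~Pi\v zorn, {\it Operator space entanglement entropy in a transverse Ising chain}, Phys. Rev. A {\bf 76} (2007), 032316.

\bibitem{PZ} T.~Prosen and M.~\v Znidari\v c, {\it Is the efficiency of classical simulations of quantum dynamics related to integrability?}, Phys. Rev. E {\bf 75} (2007), 015202.

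\bibitem{SHH} T.~Schuster, J.~Haferkamp, and H.-Y. Huang, {\it Random unitaries in extremely low depth}, Science {\bf 389} (2025), 92--96.

\bibitem{TP} M.~T. Tan and T.~Prosen, {\it Logarithmic growth of operator entanglement in a clean non-integrable circuit}, preprint, arXiv:2603.19363.

\bibitem{TD} F.~Tonetto and J.~Dubail, {\it Free fermion models with an operator entanglement growing as $O(\sqrt t)$}, preprint, arXiv:2610.05995.

\bibitem{UD} {\it Unstructured random circuits form unitary designs quickly}, preprint, arXiv:2612.28380.

\bibitem{Win} A.~Winter, {\it Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints}, Comm. Math. Phys. {\bf 347} (2016), 291--313.

\bibitem{YSMY} T.~Yada, R.~Suzuki, Y.~Mitsuhashi, and N.~Yoshioka, {\it Non-Haar random circuits form unitary designs as fast as Haar random circuits}, preprint, 2025.

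\bibitem{Yau} H.-T. Yau, {\it Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. {\bf 22} (1991), 63--80.

\bibitem{Zan} P.~Zanardi, {\it Entanglement of quantum evolutions}, Phys. Rev. A {\bf 63} (2001), 040304.

\bibitem{ZN} T.~Zhou and A.~Nahum, {\it Emergent statistical mechanics of entanglement in random unitary circuits}, Phys. Rev. B {\bf 99} (2019), 174205.

\end{thebibliography}

\end{document}
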